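\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theoremABC}{Theorem}
\renewcommand{\thetheoremABC}{\Alph{theoremABC}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\bbi}{{\bf i}}
\newcommand{\bbj}{{\bf j}}
\newcommand{\Si}{{\mathbb S}_{\bbi}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\ad}{{\mathfrak a}}
\newcommand{\oo}{{\mathfrak o}}
\newcommand{\nat}{\natural}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Real}{Re}

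\begin{document}

\title{The Atiyah--Floer conjecture for singular instanton knot homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A bypass marking on a knot in a closed oriented three-manifold makes the traceless $SU(2)$ character variety of a bridge surface a smooth monotone symplectic manifold, in which the two handlebodies determine embedded Lagrangians. We prove that their Lagrangian Floer homology, with integer coefficients, is isomorphic as an abelian group to the reduced singular instanton homology of the knot. The proof places an earring next to the bypass, trades the singular locus for a non-trivial $SO(3)$ bundle, and then splits off the earring by Weinstein composition.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Kronheimer and Mrowka \cite{KM11} define the reduced singular instanton homology $I^\nat(Y,K)$ of a knot by first attaching an {\em earring}: a small meridian, joined to the knot by an arc dual to $w_2$ of an $SO(3)$ bundle. Herald and Kirk \cite{HK} study a second marking, the {\em bypass}, which doubles a short segment of $K$ and so turns it into a theta graph $\Theta_K$. They show that the two markings act in the same way on immersed curves in the pillowcase.

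The bypass has a further property. A surface which separates its two vertices meets $\Theta_K$ in an odd number of points, so its traceless character variety has no singularities. This article proves that the Lagrangian Floer homology defined using the bypass is the instanton homology defined using the earring.

\medskip

Let $Y$ be a closed, connected, oriented three-manifold and $\Theta\subset Y$ an embedded theta graph, that is, two vertices joined by three edges. A {\em $(g,n)$ bridge splitting} of $\Theta$ is a genus $g$ Heegaard splitting $Y=Y_+\cup_S Y_-$ such that each $\Theta\cap Y_\pm$ is a boundary-parallel union of a tripod and $n-1$ arcs. Every $n$-bridge splitting of a knot $K$ gives one for $\Theta_K$: let the bypass cross $S$ next to a point of $K\cap S$.

The surface $S$ meets $\Theta$ in $m=2n+1$ points. Let $S^\circ$ be the complement of small disks around them, and let $M=R(S^\circ)$ be its traceless character variety, a closed monotone symplectic manifold of dimension $6g+4n-4$. The traceless representations which extend over $Y_\pm\setminus\Theta$ form embedded Lagrangians
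$$\Lambda_\pm\cong (S^3)^g\times (S^2)^{n-1}\subset M.$$
For example, when $g=0$, $M$ is the space of conjugacy classes of traceless tuples with $x_1\cdots x_{2n+1}=1$, and
$$\Lambda_-=\{x_1x_2=x_3x_4=\cdots=x_{2n-3}x_{2n-2}=1\}.$$
For a knot in $S^3$, $\Lambda_+$ is the image of $\Lambda_-$ under the braid of a plat presentation. We write $HF(\Lambda_+,\Lambda_-)$ for the Lagrangian Floer homology over $\ZZ$, using the unique spin structures.

\begin{theoremABC}\label{thmA}
For every knot $K$ in a closed, connected, oriented three-manifold $Y$, and every bridge splitting of $\Theta_K$, there is an isomorphism of abelian groups
$$I^\nat(Y,K)\cong HF(\Lambda_+,\Lambda_-).$$
\end{theoremABC}

We deduce this from a statement about arbitrary theta graphs. Remove small balls around the vertices of $\Theta$, and glue the two boundary spheres by an orientation-reversing map which permutes the three edges cyclically. The result is a knot $K_\Theta\subset Y\#(S^1\times S^2)$.

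\begin{theoremABC}\label{thmB}
For every bridge splitting of a theta graph $\Theta\subset Y$,
$$I^\nat\big(Y\#(S^1\times S^2),K_\Theta\big)\cong HF(\Lambda_+,\Lambda_-)^{\oplus 4}.$$
\end{theoremABC}

Both theorems are proved in Section \ref{proofs}. The first has the following consequences.

\begin{theoremABC}\label{thmC}\hfill
\begin{enumerate}
\item Horton's symplectic instanton homology $SI(Y)$ is isomorphic to the framed instanton homology $I^\sharp(Y)$, for every closed, connected, oriented $Y$.
\item For a knot in $S^3$, the rank of $HF(\Lambda_+,\Lambda_-)$ is at most the rank of reduced Khovanov homology, and it equals one only for the unknot.
\end{enumerate}
\end{theoremABC}

\begin{proof}
A Heegaard splitting is a $(g,1)$ bridge splitting of the unknot. In that case the two groups in Theorem \ref{thmA} are by definition $I^\sharp(Y)$ and $SI(Y)$ \cite{Horton}. The assertions in (2) hold for $I^\nat$ by \cite{KM11}.
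\end{proof}

The first assertion confirms a conjecture of Horton \cite{Horton}. Our isomorphisms are of ungraded groups. We do not prove that they are natural, and we do not treat links with several components or the unreduced theory; see Section \ref{questions}.

\subsection{Relation to \cite{DS} and \cite{DFL}}
Daemi, Fukaya and Lipyanskiy \cite{DFL} proved the Atiyah--Floer conjecture for admissible $SO(3)$ bundles with no singular locus. Daemi and Scaduto \cite{DS} conjecture a singular version: an isomorphism of abelian groups, for admissible links split along a surface with an odd number of punctures together with a three-punctured sphere. They prove the bound on Lagrangian intersections which it would imply, and suggest that the isomorphism itself be approached by redoing the analysis of \cite{DFL} with singularities. Theorem \ref{thmA} is the isomorphism for bridge splittings of knots, with the gauge theory in its usual form $I^\nat$.

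We use the theorem of \cite{DFL} only through its statement, and need no new analysis of instantons. By Kronheimer and Mrowka's excision theorem, $I^\nat$ of the knot $K_\Theta$ is a non-singular instanton homology group. Hence it is a Lagrangian Floer group in the moduli space of a closed surface. The new part of the argument transports that group to $M$. Since a three-punctured sphere has only one traceless representation, an earring placed beside it splits off as a tensor factor of rank two. One of the compositions needed to see this is not embedded but is a double cover. It turns out to be the cover defined by the Maslov class, and it accounts for a second factor of two.

\subsection{Context}
Lagrangian Floer groups in traceless character varieties with an odd number of punctures were introduced by Wehrheim and Woodward \cite{WWtangles}. The use of a theta graph is due to Horton \cite{Horton}, and White \cite{White} constructed an unreduced knot invariant in the same framework. The pillowcase program of \cite{HHK,CHKK,HK} pursues the same conjecture for Conway spheres. There the character variety is singular, the Lagrangians are immersed, and bounding cochains are needed \cite{CHKK,Smith}. Passing the surface through the bypass removes these difficulties, at the cost of raising the dimension.

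Invariance of Floer homology under embedded composition is a theorem of Wehrheim and Woodward \cite{WWcomp}. Section \ref{composition} adapts the proof of Lekili and Lipyanskiy \cite{LL} to coverings. Far more general immersed compositions are treated by Fukaya \cite{Fukaya}, using bounding cochains and other methods.

\section{Summary of known results}\label{summary}

\subsection{Character varieties}\label{charvar}
Regard $SU(2)$ as the unit quaternions, let $\Si$ be the two-sphere of traceless elements, and write $\kappa(A,B)=\prod_j[A_j,B_j]$. For a compact, connected, oriented surface $P$ of genus $g$ with an odd number $m\geq 3$ of boundary circles, set
$$\widetilde R(P)=\{(A,B,x)\in SU(2)^{2g}\times\Si^m~|~\kappa(A,B)x_1\cdots x_m=1\},\qquad R(P)=\widetilde R(P)/SO(3).$$
For a closed surface of genus $k\geq1$, set $\cM_k=\kappa^{-1}(-1)/SO(3)$. Its points are representations of the complement of a point $w$ with holonomy $-1$ around $w$. Likewise, for a three-manifold $W$ containing an arc $w$, $R(W)$ denotes the conjugacy classes of representations of $\pi_1(W\setminus w)$ with holonomy $-1$ around $w$.

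All points of $R(P)$ and $\cM_k$ are irreducible, and the defining equations are cut out transversely. We use the following standard facts \cite{AB,Goldman,JW,MW}; see also \cite[Section 2]{Horton}.

\begin{enumerate}
\item[(a)] With the Atiyah--Bott--Goldman form, $R(P)$ and $\cM_k$ are closed, connected, simply connected symplectic manifolds. They are monotone with one and the same constant \cite[Theorem 4.2]{MW}, and we scale so that $[\omega]=2c_1$. For $k\geq2$, $\pi_2(\cM_k)\cong\ZZ$. The varieties of the torus and of the pair of pants are single points, represented by sending two generators to $\bbi$ and $\bbj$.
\item[(b)] Let $D$ be obtained from a thickened genus $k$ surface by attaching $r$ one-handles on one side, with $w$ vertical. Then $R(D)$ embeds in $\cM_{k+r}$, is an $SU(2)^r$ bundle over $\cM_k$, and is Lagrangian in $\cM_k^-\times\cM_{k+r}$. When $k=1$ it is a Lagrangian $SU(2)^r\subset\cM_{1+r}$. The corresponding statement holds for the varieties $R(P)$.
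\item[(c)] Suppose a closed genus $k$ surface is the union of two connected surfaces $P_\pm$ and an odd number $m\ge3$ of annuli joining them, with cores $c_1,\dots,c_m$ and with $w$ in one of the annuli. Then zero is a regular value of the $m$ trace functions of the $c_i$ on $\cM_k$, and the zero set $C$ is coisotropic. The twist flows define a free action of the torus $U(1)^m/\pm1$ on $C$, and restriction $p:C\to R(P_+)\times R(P_-)$ is the symplectic quotient map.
\end{enumerate}

Each of these varieties is the quotient of a space of representations by a free $SO(3)$ action. Let $\ad$ be the associated rank three bundle and $v=w_2(\ad)$. The bundle $\ad$ is preserved by restriction to connected subspaces on which the representations remain irreducible. In (b), the vertical tangent bundle is $\ad^{\oplus r}$.

\begin{lemma}\label{w2}
$w_2(R(P))=v$ and $w_2(\cM_k)=0$. In particular $c_1(\cM_k)$ is even.
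\end{lemma}
\begin{proof}
Each factor $SU(2)$ contributes $\ad$ to the tangent bundle, and each factor $\Si$ contributes a bundle whose sum with a trivial line is $\ad$. The relation and the conjugation action each remove a copy of $\ad$. So the tangent bundle is stably $\ad^{\oplus(2g+m-2)}$, where $g=k$ and $m=0$ in the closed case.
\end{proof}

\subsection{Lagrangian Floer homology}\label{lagfloer}
All symplectic manifolds below are products of those in (a). Each is given an oriented {\em background bundle} $\cB$, and a product is given the sum of the background bundles of its factors. A {\em brane} is a closed, connected, oriented Lagrangian $L$ with a spin structure on $TL\oplus\cB|_L$, such that area equals Maslov index on $\pi_2$ relative to $L$. This monotonicity is automatic if $\pi_1(L)$ is finite.

For transverse branes, $CF(L,L')$ is the free abelian group on $L\cap L'$, and $\partial$ counts index one holomorphic strips \cite{Oh,Seidel,FOOO}. Up to sign, $\partial^2$ is multiplication by $m_0(L)-m_0(L')$, where $m_0$ counts Maslov index two disks through a point. When this number is zero we say that $HF(L,L')$ is {\em defined}. It is then invariant under Hamiltonian isotopy, and we perturb without comment to make intersections transverse and non-empty. The complex of a product is the tensor product of the complexes.

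We also allow a local system of free abelian groups on a brane, as in \cite{Damian}. A rank one local system amounts to a change of spin structure.

All homology groups are regarded as ungraded abelian groups. A finitely generated free complex and its dual then have isomorphic homology. Hence $HF(L,L')\cong HF(L',L)$, and instanton homology is unchanged by reversing orientation. We therefore suppress the signs of symplectic forms. In each product they are chosen to make the correspondence at hand Lagrangian, and our arguments apply for either overall sign.

The group $HF(\Lambda_+,\Lambda_-)$ is taken with $\cB=0$. It is defined, because an orientation-preserving diffeomorphism of $S^\circ$ carries one Lagrangian to the other.

\subsection{Instanton homology}
Let $e$ be a meridian of $K\subset Y$ and $w$ the short arc from $e$ to $K$. Let $E$ be the exterior of $K\cup e$, with boundary tori $T_1$ around $K$ and $T_2$ around $e$. Glue $T_1$ to $T_2$, interchanging meridians and longitudes and matching the ends of $w$, to obtain a closed manifold $\bar E$. Write $I(\bar E,w)$ for Floer's instanton homology over $\ZZ$ of the bundle dual to $w$, divided by the degree four involution determined by the torus.

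\begin{theorem}[Kronheimer--Mrowka]\label{KM}\hfill
\begin{enumerate}
\item $I^\nat(Y,K)\cong I(\bar E,w)$.
\item If $I^\nat(Y_2,K_2)$ is free, then $I^\nat(Y_1\#Y_2,K_1\#K_2)\cong I^\nat(Y_1,K_1)\otimes I^\nat(Y_2,K_2)$.
\item If the exterior of $K$ is irreducible with incompressible boundary, then $I^\nat(Y,K)\otimes\QQ\neq0$.
\end{enumerate}
\end{theorem}

The first two assertions are cases of the excision theorem \cite[Theorem 5.6]{KM11}. For (1), excise along $T_1$ and $T_2$. For (2), excise along the tori around $e_1$ and $K_2$. In both cases the two solid tori combine into the Hopf link in $S^3$, whose complex is $\ZZ$. In (3), the knot exterior with two meridional sutures is taut and $\bar E$ is its closure, so (1) and \cite[Theorem 7.12]{KM10} apply.

\begin{theorem}[Daemi--Fukaya--Lipyanskiy \cite{DFL}]\label{DFL}
Suppose a closed surface $\Sigma'$ of genus $k\geq2$ meets $w$ once and splits $E$ into compression bodies $W_1\supset T_1$ and $W_2\supset T_2$. Then $I(\bar E,w)\cong HF(R(W_1),R(W_2))$, where the Floer homology is taken in $\cM_k$ with integer coefficients.
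\end{theorem}

This is the main theorem of \cite{DFL}, applied to the splitting of $\bar E$ along the union of $\Sigma'$ and the torus.

\medskip

\noindent{\em Remark.} The group on the right does not depend on the coherent orientations used to define it, so we may use spin structures. Indeed, two coherent systems differ by a homomorphism to $\{\pm1\}$ from the fundamental groupoid of the space of paths between the Lagrangians. As the Lagrangians are two-connected, the fundamental group is $\pi_2(\cM_k)\cong\ZZ$, and the Maslov index is injective on it. Thus the two complexes lift to isomorphic $\ZZ$-graded complexes on the universal cover. Each Floer group is the sum of one period of the homology of this lift.

\section{Weinstein composition when the composite is a covering}\label{composition}

\begin{theorem}\label{comp}
Let $L_0\subset M_0$ and $G\subset M_0\times M_1$ be branes. Suppose that $L_0\times M_1$ meets $G$ transversely in a connected manifold $\widetilde L$. Suppose also that the projection $\pi:\widetilde L\to M_1$ is a covering of an embedded oriented Lagrangian $L$, equipped with a spin structure on $TL\oplus\cB_1|_L$.

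Then $L$ is a brane, and there is a rank one local system $\oo$ on $\widetilde L$ with the following property. For every brane $L_1\subset M_1$ transverse to $L$, there is an isomorphism
$$\Phi:CF\big(L_1,(L,\pi_*\oo)\big)\to CF(L_0\times L_1,G)$$
which commutes with $\partial$.
\end{theorem}

\begin{proof}
Set $A=L_0\times L_1$ and $B=L_0\times L$. Then $B$ and $G$ meet cleanly along $\widetilde L$. The Lagrangians $A$ and $B$ meet cleanly, with components $L_0\times\{x\}$ for $x\in L_1\cap L$. Finally, $A$ and $G$ meet transversely in $\pi^{-1}(L_1\cap L)$, and these points also lie in $B$.

\smallskip

{\em Monotonicity.} Let $u_1$ be a disk on $L$ whose boundary lifts to a loop in $\widetilde L$. Cap off the $M_0$ component of this loop by a disk $u_0$. The Maslov indices of $(u_0,u_1)$ with respect to $B$ and to $G$ agree, since $TB\cap TG$ has constant rank along the boundary. Monotonicity of $G$ and $L_0$ now gives $\area(u_1)=\mu(u_1)$. Such disks form a subgroup of finite index, so $L$ is monotone.

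\smallskip

{\em Triangles.} Consider finite energy holomorphic maps from a disk with three boundary punctures to $M_0\times M_1$, with the three sides on $A$, $B$, $G$. The limits at the punctures are unconstrained. For the Fredholm, compactness and gluing theory at clean intersections we refer to \cite{LL,Schm}. The almost complex structure depends on the point of the domain. Near the $AB$ puncture it is a product $J_0\oplus J_{1,t}$, with $J_{1,t}$ regular for $(L_1,L)$. Near the $AG$ puncture it is regular for $(A,G)$. Elsewhere it is generic, so all non-constant triangles are regular.

The constant triangle at a point of $A\cap G$ is regular of index zero. To see this, note that $TA$ is transverse to $TG$ and that
$$TB=(TA\cap TB)\oplus(TB\cap TG),$$
because $T\widetilde L$ projects isomorphically to $TL$. So there are linear symplectic coordinates in which $(TA,TB,TG)$ is a sum of copies of $(\RR,\RR,i\RR)$ and $(\RR,i\RR,i\RR)$ in $\CC$. In each summand the puncture between equal boundary conditions can be filled in. What remains is the operator of a constant strip between transverse lines, so the index is zero. An element of the kernel has zero energy by Stokes' theorem. It is therefore a constant in $TA\cap TG=0$.

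\smallskip

{\em Area and index.} The ambient manifold is simply connected and the three Lagrangians are monotone. Hence area equals Maslov index for any surface with boundary on them. It follows that there is a function $a:A\cap G\to\RR$ such that
\begin{equation}\label{action}
\area(u)-\ind(u)=a(y)-a(y')
\end{equation}
for every strip $u$ from $y'$ to $y$.

For a triangle $u$ from $L_0\times\{x\}$ to $y$, the left side of (\ref{action}) depends only on $x$ and $y$, since $L_0$ and $\widetilde L$ are connected. Compare $u$ with the concatenation of the constant triangle at a point $y'\in\pi^{-1}(x)$ and a strip from $y'$ to $y$. This shows that (\ref{action}) holds for $u$, for every such $y'$. In particular $a$ is constant on $\pi^{-1}(x)$ and descends to $L_1\cap L$. Concatenating with a constant triangle shows that (\ref{action}) also holds for strips of the pair $(L_1,L)$.

\smallskip

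{\em Compactness.} A limit of triangles of index $i\leq 1$ consists of a triangle $u$, strips at the punctures, and bubbles. Call the following components {\em extra}: spheres, disks, strips at the $BG$ puncture, and the $M_0$ components of strips at the $AB$ puncture. Each closes up to a sphere, a disk, or (as $\widetilde L$ is connected) an annulus. Its area is thus a Maslov index, which is even because the Lagrangians are oriented. Let $\alpha$ be the total area of the extra components. Additivity of area and (\ref{action}) give
$$i=\ind(u)+\sum\ind(\text{remaining strips})+\alpha.$$
Every term on the right is non-negative, so $\alpha=0$.

Hence there are finitely many triangles of index zero. The index one moduli spaces are compactified by breaking off one index one strip, either for $(A,G)$, or for $(L_1,L)$ with constant $M_0$ component. In the second case the constant is free to vary in $L_0$, so the matching condition is transverse and gluing applies.

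\smallskip

{\em The map.} The spin structures orient these moduli spaces, up to the orientation local system $\oo$ of the clean intersection $B\cap G$ \cite{FOOO,Schm}. This system does not involve $L_1$. No further twisting arises along $L_0\times\{x\}$, because $A$ and $B$ carry the same spin structure on $L_0$.

The $B$ side of a triangle projects to a path in $L$ from $x$ to $\pi(z)$, where $z\in\widetilde L$ is the limit at the $BG$ puncture. Lift this path so that it ends at $z$. It then begins at a point $\tilde x\in\pi^{-1}(x)$, and parallel transport identifies $\oo_{\tilde x}$ with $\oo_z$. Define the $(\tilde x,y)$ entry of $\Phi$ to be the signed count of index zero triangles with these data. When a strip breaks off at the $AB$ puncture, its boundary on $L$ becomes an initial segment of the path. So the ends of the index one moduli spaces give $\Phi\partial=\partial\Phi$, with the usual Koszul signs.

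By (\ref{action}), a non-constant index zero triangle has $a(y)>a(\tilde x)$. The constant triangles contribute $\pm1$ on the diagonal. Thus $\Phi$ is triangular and invertible.
\end{proof}

Write $G\circ L_0$ for $(L,\pi_*\oo)$. When $\pi$ is injective we call the composition {\em embedded}, and absorb $\oo$ into the spin structure. The theorem is symmetric in $M_0$ and $M_1$, which gives the following.

\begin{corollary}\label{adjoint}
If $G\circ L_0$ and $G\circ L_1$ are embedded compositions, then
$$HF(L_1,G\circ L_0)\cong HF(L_0\times L_1,G)\cong HF(L_0,G\circ L_1),$$
and if one of these groups is defined, so are the others.\qed
\end{corollary}

As a first application we recover invariance under stabilization; compare \cite{WWtangles,Horton}.

\begin{lemma}\label{stab}
Stabilizing the Heegaard splitting away from $\Theta$ does not change $HF(\Lambda_+,\Lambda_-)$.
\end{lemma}
\begin{proof}
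Let $A,B$ be the holonomies of the two new curves. The new Lagrangians are $\Lambda_+'\cong\Lambda_+\times SU(2)$, on which $A=1$ and $B$ is free, and $\Lambda'_-\cong\Lambda_-\times SU(2)$, on which $B=1$ and $A$ is free. Let $G=\{A=1\}$ be the one-handle correspondence. It is simply connected, and $w_2(G)=v+v=0$. Both compositions $G\circ\Lambda_+=\Lambda_+'$ and $G\circ\Lambda_-'=\Lambda_-$ are embedded. Apply Corollary \ref{adjoint}.
\end{proof}

\section{The exterior of $K_\Theta$ and its character varieties}\label{exterior}

Fix a $(g,n)$ bridge splitting of $\Theta$ with $g\geq2$. Set $m=2n+1$ and $h=2g+2n$.

\subsection{A decomposition}\label{decomp}
Let $X_\pm$ be the exterior of $\Theta$ in $Y_\pm$. Its boundary consists of a copy $S_\pm$ of $S^\circ$, a pair of pants $Q_\pm$ around the vertex, and annuli. It is obtained from a collar of $Q_\pm$ by attaching $g+n-1$ one-handles. Thus $\pi_1(X_\pm)$ is the free product of $\pi_1(Q_\pm)$ with a free group, and $n-1$ of the free generators are meridians of the arcs. Fixing the representation on $Q_\pm$ identifies $\Lambda_\pm$ with $SU(2)^g\times\Si^{n-1}$.

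Glue $Q_+$ to $Q_-$ as in the definition of $K_\Theta$, and call the result of this identification $Q$. Then $X=X_+\cup_Q X_-$ is a handlebody of genus $h$. Its boundary $\Sigma$ is the union of $S_+$, $S_-$, and $m$ annuli. The cores $c_1,\dots,c_m$ of the annuli are meridians of $K_\Theta$, and we number them so that $c_1,c_2,c_3$ bound $Q$.

The exterior of $K_\Theta$ is obtained from $X$ by gluing $S_+$ to $S_-$. We write it as $X\cup_\Sigma U$, where
$$U=(\Sigma\times[0,1])\cup(S^\circ\times[-1,1]),$$
with $S^\circ\times\{\pm1\}$ attached to $S_\pm\times\{1\}$. Thus $\partial U=\Sigma\sqcup T_1$, and $U$ is a regular neighborhood of $T_1\cup S^\circ$.

The surface $S^\circ$ is a disk with $h$ bands. So $U=D'\cup_{\Sigma'}U'$, where $D'$ is $\Sigma\times[0,1]$ with one one-handle, $\Sigma'$ has genus $h+1$, and $U'$ is obtained from $\Sigma'\times[0,1]$ by attaching $h$ two-handles. In particular, $U'$ is a compression body with inner boundary $T_1$.

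Let $X_0$ be a regular neighborhood of a slightly shrunken copy of $Q$ in the interior of $X$. It is a genus two handlebody, with boundary $\Sigma_2$. The closure $D$ of $X\setminus X_0$ is $\Sigma_2\times[0,1]$ with $h-2$ one-handles. Take the earring $e$ to be a curve in $Q\cap X_0$ parallel to $c_1$, and let $Z$ be its exterior in $X_0$. Since $e$ is a core of $X_0$, $Z$ is $T_2\times[0,1]$ with one one-handle. Altogether, the exterior of $K_\Theta\cup e$ is
\begin{equation}\label{pieces}
E=Z\cup_{\Sigma_2}D\cup_\Sigma D'\cup_{\Sigma'}U'.
\end{equation}
The arc $w$ crosses each of the three surfaces once, meeting $\Sigma$ in the annulus around $c_1$.

Fact (b) gives Lagrangians
$$L_Z=R(Z)\subset\cM_2,\qquad L_X=R(Z\cup D)\subset\cM_h,\qquad L_X'=R(Z\cup D\cup D'),\ L_U'=R(U')\subset\cM_{h+1},$$
and correspondences $H=R(D)$ and $H'=R(D')$. The compositions $H\circ L_Z=L_X$ and $H'\circ L_X=L_X'$ are embedded.

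Fact (c), applied to $\Sigma$, gives
$$p:C\to N=R(S_+)\times R(S_-),$$
and we regard $C$ as a Lagrangian in $N\times\cM_h$. Applied to $\Sigma_2$ and the curves parallel to $c_1,c_2,c_3$, it gives a Lagrangian three-torus $\TT\subset\cM_2$. Let $\Delta\subset N$ be the graph of the identification of $S_+$ with $S_-$, and set
$$L_U=p^{-1}(\Delta)\subset\cM_h.$$
Since $p$ is a submersion with connected fibers, $L_U$ is the embedded composition of $C$ and $\Delta$.

\medskip

\noindent{\em Remark.} The pieces $X_\pm$ are standard, and every permutation of the boundary circles of $Q_\pm$ extends over $X_\pm$. Hence $X$, with all of the structure above, depends only on $(g,n)$. So do $L_Z$, $H$, $C$, $\TT$ and $\Lambda_+\times\Lambda_-\subset N$. The pair $(Y,\Theta)$ enters only through the identification of $S_+$ with $S_-$.

\subsection{The piece $U$}

\begin{lemma}\label{double}
The submanifolds $L_U'$ and $H'$ of $\cM_{h+1}$ meet transversely in $R(U)$. The restriction $\pi:R(U)\to\cM_h$ is a double covering of $L_U$.
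\end{lemma}
\begin{proof}
Take cohomology with adjoint coefficients at a point of $R(U)$. The curves $c_i$ are homotopic into $T_1$, where the holonomy is generated by $\bbi$ and $\bbj$, so they are traceless. As $m$ is odd, the restriction to $S^\circ$ is irreducible. Also $H^*(T_1)=0$.

By Mayer--Vietoris, $TL_U'\cap TH'=H^1(U)$. Now
$$H^1(U)\cong H^1(U,T_1)\cong H^1(S^\circ,\partial S^\circ).$$
By irreducibility this has dimension $-3\chi(S^\circ)=3h-3$. That is the dimension of a transverse intersection, since $L_U'$ has dimension $3h$ and $H'$ has codimension three. The map $\pi$ is an immersion because $H^1(U,\Sigma)\cong H^0(S^\circ)=0$.

A point of $\cM_h$ extends over $U$ exactly when its restrictions to $S_+$ and $S_-$ are conjugate. We saw that it then lies in $C$, so the image of $\pi$ is $L_U$. The extensions correspond to the choices of conjugating element, and by irreducibility there are two.
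\end{proof}

\begin{lemma}\label{simply}
The manifold $R(U)$ is connected and simply connected. Moreover, $M$ contains a two-sphere with odd Chern number.
\end{lemma}
\begin{proof}
The space $U\setminus w$ is homotopy equivalent to the punctured torus $T_1\setminus w$ with $S^\circ$ attached along $m$ meridians. Fix the representation on the punctured torus. What remains is a representation of $\pi_1(S^\circ)$, together with elements $z_1,\dots,z_m\in SU(2)$ conjugating the holonomies of the meridians to those of the boundary circles. After multiplying each $z_i$ by a constant, we obtain $R(U)=\cF/SU(2)$, where
$$\cF=\{(A,B,z)\in SU(2)^{2g}\times SU(2)^m~|~\kappa(A,B)\,\xi(z)=1\},\qquad \xi(z)=\prod_i z_i\bbi z_i^{-1}.$$
Here $SU(2)$ acts freely, by conjugation on $A,B$ and left multiplication on $z$. The space $\cF$ is a $U(1)^m$ bundle over $\widetilde R(S^\circ)$, hence a manifold of dimension $6g+3m-3$.

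Deleting a real algebraic subset of codimension at least three from a manifold changes neither $\pi_0$ nor $\pi_1$. The map $\kappa$ is a submersion at irreducible tuples, so it is a trivial fiber bundle over $SU(2)\setminus\{1\}\cong\RR^3$. The reducible tuples have dimension $2g+2$, so $\kappa^{-1}(1)$ has codimension three when $g\geq2$. Hence $\kappa^{-1}(-1)$ is connected and simply connected.

Since $m$ is odd, $1$ is a regular value of $\xi$. Therefore
$$\cF\setminus\{\xi=1\}\cong\kappa^{-1}(-1)\times\big(SU(2)^m\setminus\xi^{-1}(1)\big)$$
is connected and simply connected. Its complement $\kappa^{-1}(1)\times\xi^{-1}(1)$ has codimension three in $\cF$. So $\cF$ is connected and simply connected, and so are its quotients $R(U)$ and $\widetilde R(S^\circ)$.

The last space is the frame bundle of $\ad$ over $M$. Hence $\pi_2(M)\to\pi_1(SO(3))$ is onto, which means that $v$ is non-zero on some sphere. By Lemma \ref{w2}, $v\equiv c_1(M)$ modulo two.
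\end{proof}

\begin{lemma}\label{maslov}
The group $\pi_1(L_U)$ has order two, and a disk in $\cM_h$ bounded by its generator has Maslov index congruent to $2$ modulo $4$. The group $\pi_1(C)$ is finite.
\end{lemma}
\begin{proof}
The first assertion follows from Lemmas \ref{double} and \ref{simply}. Choose a sphere $\sigma$ in $N$ with odd Chern number, based at a point of $\Delta$. Lift it to a disk $u$ in $C$ with boundary in one fiber of $p$. This fiber lies in $L_U$. Along $C$ there is a symplectic splitting $T\cM_h\cong p^*TN\oplus\CC^m$, in which $TL_U=p^*T\Delta\oplus\RR^m$. Hence $\mu(u)=2c_1(\sigma)\equiv2$ modulo $4$.

Since $c_1(\cM_h)$ is even, the Maslov index modulo $4$ depends only on the class of the boundary in $\pi_1(L_U)$. So $\partial u$ is the generator.

Finally, $N$ is simply connected, so $\pi_1(C)$ is generated by loops in a fiber. It is therefore a quotient of $\pi_1(L_U)$.
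\end{proof}

\subsection{The pieces $D$ and $Z$}
The next lemma is what allows the earring to be separated from the rest of the knot.

\begin{lemma}\label{split}
The submanifolds $H$ and $C$ of $\cM_h$ are transverse. The map $H\cap C\to N\times\cM_2$ is an embedding with image $\Lambda_+\times\Lambda_-\times\TT$.
\end{lemma}
\begin{proof}
The group $\pi_1(D\setminus w)$ is the free product of $\pi_1(\Sigma_2\setminus w)$ with a free group of rank $h-2$. The curves $c_1,c_2,c_3$ are parallel into $\Sigma_2$, where by (c) their traces cut out $\TT$ transversely. The curves $c_4,\dots,c_m$ are conjugate to distinct free generators. This proves transversality.

The manifold $D$ is the union of $\Sigma_2\times[0,1]$ with copies of $X_+$ and $X_-$, attached along the two pairs of pants. So a point of $H\cap C$ is a point of $\TT$ together with traceless extensions over $X_+$ and $X_-$. The restriction to each pair of pants is the unique traceless representation, and its stabilizer is the center. By Section \ref{decomp}, the extensions over $X_\pm$ are therefore parameterized diffeomorphically by $\Lambda_\pm$.
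\end{proof}

\begin{lemma}\label{circle}
After a small Hamiltonian isotopy, $L_Z$ and $\TT$ meet transversely in two points of opposite sign.
\end{lemma}
\begin{proof}
Send the longitude and meridian of $e$ to $\bbi$ and $\bbj$. The holonomy $b$ of $c_2$ then identifies $L_Z$ with $SU(2)$. Up to constant factors, the traces of $c_1,c_2,c_3$ restrict to $0$, $\Real(b)$ and $\Real(\bbi b)$. Hence $L_Z$ and $\TT$ meet cleanly along the circle $\{e^{\tau\bbi}\bbj\}$. Perturb using a Morse function on the circle with two critical points \cite{Pozniak}.
\end{proof}

\subsection{Spin structures}\label{spin}
Give $\cM_{h+1}$ the zero background bundle, and give $\cM_h$ and $\cM_2$ the bundle $\ad$. Let $\ad_\pm$ be the bundles on $N$ pulled back from $R(S_\pm)$. Write $N_\pm$ for $N$ with background bundle $\ad_\pm$. By Lemma \ref{w2} and facts (b) and (c), the Lagrangians have the following second Stiefel--Whitney classes.
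$$
\begin{array}{c|c|c}
\text{Lagrangian}&\text{ambient manifold}&w_2\\ \hline
H'&\cM_h\times\cM_{h+1}&v\\
H&\cM_h\times\cM_2&(h-2)v=0\\
C&N_+\times\cM_h&v+v=0\\
L_U&\cM_h&v\\
\Delta&N_+\text{ or }N_-&v\\
\mathrm{Id}_N&N_+\times N_-&w_2(\ad_+)+w_2(\ad_-)
\end{array}
$$
In each row this class equals the restriction of $w_2$ of the background bundle. The remaining Lagrangians are products of spheres and circles on which $\ad$ is trivial. So all the required spin structures exist.

All of these Lagrangians have finite fundamental group except $\TT$, whose monotonicity will follow from Theorem \ref{comp}. On the simply connected ones, spin structures are unique and local systems are trivial. We fix the spin structure on $C$ once for each $(g,n)$.

\section{Proofs of the main theorems}\label{proofs}

We first dispose of the double cover.

\begin{lemma}\label{lift}
Let $L\subset\cM_h$ be a simply connected brane transverse to $L_U$, and suppose that $\partial^2=0$ on $CF(L,(L_U,\pi_*\ZZ))$. Then $\partial^2=0$ on $CF(L,L_U)$, and
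$$HF\big(L,(L_U,\pi_*\ZZ)\big)\cong HF(L,L_U)^{\oplus2}.$$
\end{lemma}
\begin{proof}
The first complex is generated by the points of $R(U)$ over $L\cap L_U$. Its differential counts strips together with a lift of their boundary on $L_U$. Since $L$ and $R(U)$ are simply connected and $c_1(\cM_h)$ is even, the index of a lifted strip is determined modulo $4$ by its ends. So the complex is relatively $\ZZ/4$ graded.

By Lemma \ref{maslov}, the two points over a given intersection point have degrees which differ by two. Hence $\pi$ maps the summand of degree $j\in\ZZ/4$ isomorphically onto the summand of $CF(L,L_U)$ of degree $j$ modulo $2$. This map commutes with $\partial$.
\end{proof}

\begin{proposition}\label{tensor}
For each $(g,n)$ with $g\geq2$ there is a free $\ZZ/2$ graded complex $V$, with one generator in each degree, such that for every $(g,n)$ bridge splitting of a theta graph,
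$$I^\nat\big(Y\#(S^1\times S^2),K_\Theta\big)\cong H_*\big(CF(\Lambda_+,\Lambda_-)\otimes V\big)^{\oplus2}.$$
\end{proposition}

\begin{proof}
By Theorems \ref{KM}(1) and \ref{DFL}, applied to the surface $\Sigma'$ in (\ref{pieces}), the left side is $HF(L_U',L_X')$. We transform this group in four steps.

\smallskip

{\em Step 1.} The composition $H'\circ L_X=L_X'$ is embedded, so Theorem \ref{comp} gives
$$HF(L_U',L_X')\cong HF(L_U'\times L_X,H').$$
The group on the right is defined, since these Lagrangians bound no disks of Maslov index two. By Lemmas \ref{double} and \ref{simply}, Theorem \ref{comp} also applies to $H'\circ L_U'$. Its local system $\oo$ is trivial, whichever spin structure is used on $L_U$, because $R(U)$ is simply connected. So the same group is $HF(L_X,(L_U,\pi_*\ZZ))$. By Lemma \ref{lift}, for either spin structure on $L_U$,
$$HF(L_U',L_X')\cong HF(L_X,L_U)^{\oplus2}.$$

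{\em Step 2.} The composition $C\circ\Delta$ is embedded and equals $L_U$ with one of its spin structures. By Theorem \ref{comp},
$$HF(L_X,L_U)\cong HF(\Delta\times L_X,C),$$
where the right side is computed in $N_+\times\cM_h$.

\smallskip

{\em Step 3.} Consider the correspondence
$$G=\mathrm{Id}_N\times H\subset(N_+\times\cM_h)\times(N_-\times\cM_2).$$
The composition $G\circ(\Delta\times L_Z)=\Delta\times L_X$ is embedded. By Lemma \ref{split}, so is $G\circ C=\Lambda_+\times\Lambda_-\times\TT$. In particular $\TT$ is monotone. Since $\Lambda_\pm$ are simply connected, the spin structure on $G\circ C$ is a product, for some spin structure on $\TT$. That spin structure is determined by $G$ and $C$, so it depends only on $(g,n)$. Corollary \ref{adjoint} gives
$$HF(\Delta\times L_X,C)\cong HF(\Delta\times L_Z,\ \Lambda_+\times\Lambda_-\times\TT).$$

{\em Step 4.} The last complex is $CF(\Delta,\Lambda_+\times\Lambda_-)\otimes V$, where $V=CF(L_Z,\TT)$. By Lemma \ref{circle} we may take $V$ to have one generator in each degree. In $N_-$, the factor $R(S_+)$ has zero background bundle. So Theorem \ref{comp}, applied to the correspondence $\Delta$, gives
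$$HF(\Delta,\Lambda_+\times\Lambda_-)\cong HF(\Lambda_+,\Lambda_-).$$
Since $\partial^2$ vanishes on the tensor product and on its first factor, it vanishes on $V$. The proposition now follows from the K\"unneth formula.
\end{proof}

Let $\Theta_0\subset S^3$ be the planar theta graph, and let $J=K_{\Theta_0}\subset S^1\times S^2$. This knot is the closure of a three-strand braid, and its exterior is a pair of pants bundle over the circle.

\begin{proof}[Proof of Theorem \ref{thmB}]
By Lemma \ref{stab} we may assume that $g\geq2$. If the differential of $V$ were non-zero, then $V\otimes\QQ$ would be acyclic. The graph $\Theta_0$ has a $(g,n)$ bridge splitting, so Proposition \ref{tensor} would give $I^\nat(S^1\times S^2,J)\otimes\QQ=0$. But the exterior of $J$ is irreducible with incompressible boundary, so this contradicts Theorem \ref{KM}(3). Hence $V=\ZZ^2$ with zero differential, and the theorem follows from Proposition \ref{tensor}.
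\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
For the $(0,1)$ bridge splitting of $\Theta_0$, the variety $M$ is a point. Theorem \ref{thmB} therefore gives $I^\nat(S^1\times S^2,J)\cong\ZZ^4$.

The graph $\Theta_K$ is the connected sum of $K$ with $\Theta_0$ along an edge. Hence $K_{\Theta_K}=K\#J$. By Theorem \ref{KM}(2) and Theorem \ref{thmB},
$$I^\nat(Y,K)^{\oplus4}\cong I^\nat\big(Y\#(S^1\times S^2),K\#J\big)\cong HF(\Lambda_+,\Lambda_-)^{\oplus4}.$$
All these groups are finitely generated, so the structure theorem for abelian groups gives $I^\nat(Y,K)\cong HF(\Lambda_+,\Lambda_-)$.
\end{proof}

\section{Illustration by example}

For a knot in $S^3$, fixing the representation near the bypass identifies $\Lambda_+\cap\Lambda_-$ with the set of representations of the knot group which send a chosen meridian to $\bbi$. This set consists of one abelian point and a circle for each irreducible traceless character.

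For the $(3,7)$ torus knot, the Lagrangians are two copies of $S^2\times S^2$ in the eight-dimensional character variety of the seven-punctured sphere. By Theorem \ref{thmA} their Floer homology has rank nine. This agrees with the count obtained from immersed curves in \cite[Section 7]{HK}.

For the $(4,5)$ torus knot, the Lagrangians are two copies of $(S^2)^3$ in the twelve-dimensional character variety of the nine-punctured sphere. They meet in a point and four circles, giving nine generators \cite{HHK}, while $I^\nat$ has rank seven \cite{KM14}. So Theorem \ref{thmA} shows that the count of holomorphic strips is non-zero. In the pillowcase, this is the knot which led to the introduction of bounding cochains in \cite{CHKK}. None are needed here.

\section{Some questions and problems}\label{questions}

\subsection{}
Extend Theorem \ref{thmA} to links. This would also cover the unreduced groups of \cite{WWtangles,White}. Our argument removes the singular locus by excising a torus on which the bundle is non-trivial. For a component disjoint from the theta graph, the bundle is trivial on the boundary of its neighborhood, and this step is not available.

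\subsection{}
Can the isomorphism be chosen to preserve the $\ZZ/2$ grading and to commute with cobordism maps? The grading is lost in our proof because $V$ has a generator in each degree.

\subsection{}
A Conway sphere pushed across one vertex of the bypass has five punctures, and its character variety is a smooth del Pezzo surface. How are the Lagrangians which a tangle determines in this surface related to its immersed curve in the pillowcase, and to the correspondence of \cite{HK}?

\end{document}
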